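\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\PG}{\mathrm{PG}}

\title[The second largest complete arc in $\PG(2,q)$, $q$ even]{Nodal Frobenius nonclassical curves and the second largest complete arc in $\PG(2,q)$, $q$ even}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article we bound the size of the second largest complete arc in $\PG(2,q)$, $q$ even, in terms of the order $r$ of the largest proper subfield of $\F_q$. We show that a complete arc which is not a hyperoval has fewer than $49q/50+2$ points if $r\le 32$, and at most $q-1-(q-4)/(r+2)$ points otherwise. In particular, for $q=2^e$ with $e$ prime, the gap between the two largest sizes of complete arcs grows linearly in $q$. The best bound previously known for even non-square $q$ was Voloch's $q-\sqrt{2q}+2$. The main ingredient holds in any characteristic: an irreducible nodal $q$-Frobenius nonclassical plane curve of degree between $2$ and $q/50$ is nonsingular, and the inseparable degree of its Gauss map is the order of a subfield of $\F_q$.
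\end{abstract}

\maketitle

\section{Introduction}

An arc in the projective plane $\PG(2,q)$ is a set of points no three of which are collinear. It is called complete if it is not contained in a larger arc. An arc has at most $q+1$ points if $q$ is odd and at most $q+2$ points if $q$ is even. Both bounds are attained, and arcs with $q+2$ points are called hyperovals. Arcs are the geometric counterpart of linear MDS codes of dimension three; we refer to \cite{BL2,Hi} for background.

A classical problem, going back to Segre \cite{Se}, is the following: \textit{how large can a complete arc be, if it is not of the largest possible size?} This second largest size is denoted by $m'(2,q)$. For $q$ even, the following is known.
\begin{enumerate}
\item Segre \cite{Se} proved that $m'(2,q)\le q-\sqrt q+1$. If $q>4$ is a square, equality holds, see \cite{BS,FHT,Ke}.
\item If $q$ is a square, Hirschfeld and Korchm\'aros \cite{HK} proved that a complete arc with fewer than $q-\sqrt q+1$ points has at most $q-2\sqrt q+6$ points.
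\item If $q$ is not a square, Voloch \cite{V2} proved in 1991 that $m'(2,q)\le q-\sqrt{2q}+2$. To our knowledge this has remained the best bound, see \cite{BL1,BL2}.
\end{enumerate}

Over prime fields much more is true: Voloch \cite{V1} showed that $m'(2,p)\le 44p/45+8/9$. The reason for the difference is the following. Segre associated to an arc a plane curve with many rational points, and the bounds of St\"ohr and Voloch \cite{SV} for the number of these points are strong unless the curve has Frobenius nonclassical components. Over $\F_p$ such components are ruled out by their small degree, but this argument is not available in small characteristic. As a result, for even non-square $q$ it has been open whether the order of magnitude of $q-m'(2,q)$ is $\sqrt q$, as for squares, or larger.

In this paper we show that it is larger, and we determine it when $q=2^e$ with $e$ prime. Let $q\ge 8$ be even and let $r$ be the order of the largest proper subfield of $\F_q$. In Corollary \ref{cor:second} we prove that
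\begin{equation}\label{eq:intro}
m'(2,q)<\frac{49}{50}\,q+2 \quad\text{if } r\le 32, \qquad\quad m'(2,q)\le q-1-\frac{q-4}{r+2}\quad\text{if } r\ge 64.
\end{equation}
The first bound applies to every prime exponent $e$ and is an analogue in characteristic two of Voloch's theorem for prime fields. For $r=\sqrt q$ the second bound is exactly Segre's sharp bound. Together they improve (3) for every non-square $q\ge 2^{13}$, and give $m'(2,q)<q-q^{2/3}+2q^{1/3}$ for every non-square $q\ge 2^{17}$. We obtain \eqref{eq:intro} from a restriction on the size of any complete arc with at least $49q/50+2$ points (Theorem \ref{thm:arcs}), which also improves (2) for $q\ge 2^{14}$. We do not determine the exact value of $m'(2,q)$ for non-square $q$.

Like Segre and Voloch, we work with the curve associated to the arc. For $q$ even its only singularities turn out to be nodes. Nonsingular plane curves with inseparable Gauss map were described by Pardini \cite{Pa} and Homma \cite{Ho}, and the Frobenius nonclassical ones were studied by Hefez and Voloch \cite{HV}. Our main step is to show that a nodal curve whose Gauss map is inseparable of large degree, and whose genus is large, cannot have any nodes. For this we use Halphen's principle that a curve of large genus lies on a surface of small degree. This principle has been applied to maximal curves by Korchm\'aros and Torres \cite{KT} and recently by Ma and Wang \cite{MW}; here we apply it to a Frobenius root of the Gauss map.

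In the second section we collect some facts on the Gauss map of a nodal curve and two lemmas on surfaces. The third section contains the nonsingularity result just described. In the fourth section we show that a nodal Frobenius nonclassical curve of small degree determines a subfield of $\F_q$. In the last section we apply these results to arcs.

\section{Preliminary results}

In this section we fix the notation and prove some auxiliary statements. The first subsection deals with plane curves, the second one with surfaces. Throughout, $\K$ is an algebraically closed field of characteristic $p>0$. Only in Section \ref{sec:arcs} will we assume that $p=2$.

For triples $v$ and $w$ we write $v\cdot w=\sum v_iw_i$, and $v\times w$ for the vector product. If $n$ is a power of $p$, we write $v^n=(v_0^n,v_1^n,v_2^n)$. Further, $X=(X_0,X_1,X_2)$ is a triple of variables, $\partial_i=\partial/\partial X_i$ and $\nabla=(\partial_0,\partial_1,\partial_2)$. Near a point $P$, a morphism to $\PP^2$ will always be represented by a triple of regular functions not all vanishing at $P$.

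\subsection{Nodal plane curves and their Gauss map}\label{sec:gauss}

A plane curve is called \emph{nodal} if all its singular points, if any, are ordinary double points. Let $\cC\colon \varphi(X)=0$ be an irreducible nodal curve of degree $d\ge 2$ over $\K$, let $\cX$ be its nonsingular model and let $g$ be the genus of $\cX$. The valuation at $P\in\cX$ is denoted by $v_P$.

The natural morphism $x\colon\cX\to\PP^2$ is an immersion. Hence $x\times dx$ is a triple of sections of $x^*\cO(2)\otimes\Omega_{\cX}$ without common zeros. It defines the Gauss map, which sends $P$ to the tangent line of the branch of $\cC$ corresponding to $P$. Let $\nu$ be the inseparable degree of the Gauss map, that is, the largest power of $p$ such that the ratios of its coordinates are $\nu$-th powers in $\K(\cX)$. We can then write the Gauss map as $z^\nu$, where $z\colon\cX\to\PP^2$ is a morphism such that $z\times dz\ne0$. Setting $d^*:=\deg z^*\cO(1)$, we have
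\begin{equation}\label{eq:tangent}
z^\nu\cdot x=0,\qquad z^\nu\cdot dx=0
\end{equation}
and
\begin{equation}\label{eq:class}
\nu d^*=2g-2+2d\le d(d-1).
\end{equation}
This notation is kept until the end of Section \ref{sec:frob}.

\begin{lemma}\label{lem:gauss}
The following hold.
\begin{enumerate}
\item $\nu\le d$.
\item The morphism $(x,z)\colon\cX\to\PP^2\times\PP^2$ is a closed embedding.
\item Near any $P\in\cX$ one has $\nabla\varphi(x)=w\,z^\nu$ for a function $w$ with $0\le v_P(w)\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Equation \eqref{eq:tangent}, the function $z(P)^\nu\cdot x=(z(P)-z)^\nu\cdot x$ vanishes at $P$ to order at least $\nu$, so (1) follows from B\'ezout's theorem. Part (2) holds because $x$ is an immersion and the two branches at a node have distinct tangents. In (3), the function $w$ is a unit if $x(P)$ is a nonsingular point of $\cC$. At a node we have formally $\varphi=\varphi_1\varphi_2$, and on the branch $\varphi_1=0$ one has $\nabla\varphi=\varphi_2\nabla\varphi_1$ with $v_P(\varphi_2)=1$.
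\end{proof}

From now on we identify $\cX$ with its image in $\PP^2\times\PP^2$.

\begin{definition}
Let $q$ be a power of $p$. The curve $\cC$ is called $q$-Frobenius nonclassical if $\varphi$ divides $X^q\cdot\nabla\varphi$.
\end{definition}

We do not require $\cC$ to be defined over $\F_q$. The next lemma is a form of standard estimates from \cite{SV,HV}; we include a short proof.

\begin{lemma}\label{lem:SV}
Suppose that $\cC$ is $q$-Frobenius nonclassical with $d<q$, and let $\mu:=q/\nu$. Then $x^\mu\cdot z=0$ on $\cX$. Moreover,
\[
(\nu+2)d^*\ge(\mu+2)d\qquad\text{and}\qquad d\ge\frac{q-4}{\nu+2}+3.
\]
\end{lemma}

\begin{proof}
Since $\nu\le d<q$, the number $\mu$ is a power of $p$ larger than $1$. The hypothesis means that $x^q\cdot z^\nu=0$. Hence $x^\mu\cdot z=0$, and by differentiating $x^\mu\cdot dz=0$. It follows that $z\times dz$ is proportional to $x^\mu$. As the coordinates of $x^\mu$ have no common zero, the factor of proportionality is a nonzero global section of a line bundle of degree $2d^*+2g-2-\mu d$. This degree is therefore nonnegative, which by Equation \eqref{eq:class} is the first inequality. Multiplying it by $\nu$ and using $\nu d^*\le d(d-1)$ gives $(\nu+2)(d-1)\ge q+2\nu$, which is the second one.
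\end{proof}

\subsection{Two lemmas on surfaces}

We use the adjunction formula, the Hodge index theorem and Castelnuovo's contraction criterion as in \cite[Chapter V]{Ha}. The first lemma is a well-known consequence of the index theorem.

\begin{lemma}\label{lem:hodge}
Let $\Gamma,M,H$ be divisors on a nonsingular projective surface. Suppose that $\Gamma^2>0$ and that $M^2$, $H^2$, $M\cdot\Gamma$ and $H\cdot\Gamma$ are nonnegative. Then
\[
H^2\,\Gamma^2\le(H\cdot\Gamma)^2\qquad\text{and}\qquad (M\cdot H)\,\Gamma^2\le2(M\cdot\Gamma)(H\cdot\Gamma).
\]
\end{lemma}

\begin{proof}
Write $M=\alpha\Gamma+M'$ and $H=\beta\Gamma+H'$ with $M'\cdot\Gamma=H'\cdot\Gamma=0$, so that $\alpha,\beta\ge0$. The intersection form is negative semidefinite on the orthogonal complement of $\Gamma$, which gives the first inequality. Further, $-M'^2\le\alpha^2\Gamma^2$ and $-H'^2\le\beta^2\Gamma^2$. Hence $M'\cdot H'\le\alpha\beta\,\Gamma^2$ by the Cauchy--Schwarz inequality, and $M\cdot H\le 2\alpha\beta\,\Gamma^2$.
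\end{proof}

Let $S$ be a nonsingular projective surface and $\pi\colon S\to\PP^2$ a generically finite separable morphism. By the \emph{ramification divisor} $R$ of $\pi$ we mean the divisor of its Jacobian determinant, contracted curves included. It is effective, and $R\sim K_S+3H$, where $H$ is the pull-back of a line.

If $F_1,F_2$ are functions on $\PP^2\times\PP^2$ that are regular near a point $P\in\cX$ and vanish on $\cX$, we denote by $J(F_1,F_2)$ the restriction to $\cX$ of their Jacobian determinant with respect to two affine coordinates of the \emph{second} factor. Its valuation at $P$ does not depend on the choice of these coordinates, and does not change if $F_1,F_2$ are multiplied by units. The proof of the next lemma is N\'eron's smoothening process, see \cite[Section 3.3]{BLR}.

\begin{lemma}\label{lem:neron}
Let $V\subset\PP^2\times\PP^2$ be an irreducible surface containing $\cX$. Suppose that the first projection $V\to\PP^2$ is \'etale at the generic point of $\cX$. Then there exist a nonsingular projective surface $S$ and a birational morphism $S\to V$ with the following properties.
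\begin{enumerate}
\item It is an isomorphism over the generic point of $\cX$. The strict transform of $\cX$ is isomorphic to $\cX$, and we identify the two.
\item Let $R$ be the ramification divisor of the morphism $S\to\PP^2$ induced by the first projection. For any $P\in\cX$ and any $F_1,F_2$ that are regular near $P$ and vanish on $V$, one has
\[
(R\cdot\cX)_P\le v_P(J(F_1,F_2)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $P\in\cX$. Choose formal coordinates $u,v$ on the first plane such that the branch corresponding to $P$ is $v=0$. Then $u$ is a local parameter of $\cX$ at $P$. Subtracting suitable power series in $u$ from two affine coordinates of the second plane, we obtain $w_1,w_2$ such that $\cX$ is given by $v=w_1=w_2=0$.

Any element $F$ of the ideal of $V$ in $\K[[u,v,w_1,w_2]]$ vanishes on $\cX$. We denote by $L_F\in\K[[u]]^3$ its linear part with respect to $v,w_1,w_2$. These linear parts form a module $\cM$, which has rank two, because $V$ is nonsingular at the generic point of $\cX$. Let $\ell$ be the valuation of the minor of a basis of $\cM$ corresponding to $w_1,w_2$. It is finite by the \'etaleness assumption, and $\ell\le v_P(J(F_1,F_2))$ for all $F_1,F_2$ as in (2). By the Jacobian criterion, $V$ is nonsingular at $P$ if and only if $\cM$ is saturated in $\K[[u]]^3$.

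Suppose that $\cM$ is not saturated, and blow up $P$. At the point of the strict transform of $\cX$ above $P$ we have coordinates $u,v/u,w_1/u,w_2/u$. For $F$ as above, $F/u$ lies in the ideal of the strict transform of $V$ and has linear part $L_F$. If $u$ divides $L_F$, then also $F/u^2$ lies in this ideal, and it has linear part $L_F/u$. Hence the new module of linear parts, which still has rank two, strictly contains $\cM$. In particular the new value of $\ell$ is strictly smaller.

After $i\ge0$ such steps we therefore arrive at a nonsingular point, with coordinates $u,v'=v/u^i,w_1/u^i,w_2/u^i$ and invariant $\ell'\le\ell-i$. There, the restriction to $\cX$ of the cotangent sheaf of the surface, taken modulo $du$ and $dv'$, has length $\ell'$. So the restriction of $du\wedge dv'$ to $\cX$ vanishes to order $\ell'$, and that of $du\wedge dv=u^i\,du\wedge dv'$ vanishes to order $i+\ell'\le\ell$.

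Doing this at each of the finitely many points of $\cX$ that are singular on $V$, we obtain a surface that is nonsingular along $\cX$ and satisfies the inequality in (2). Its remaining singularities can be resolved without changing its nonsingular locus, see \cite{Li}.
\end{proof}

\section{Nodal curves with a highly inseparable Gauss map}\label{sec:smooth}

Throughout this section we assume that
\begin{equation}\label{eq:hyp}
\nu^2d^*\ge48\,d^2,
\end{equation}
and our goal is to show that $\cC$ is then nonsingular. Note that Equations \eqref{eq:class} and \eqref{eq:hyp} together with Lemma \ref{lem:gauss} imply $d\ge\nu\ge49$. In the first subsection we extend the morphism $z$ from $\cX$ to a surface $S$ covering the plane. In the second one we show that this covering has degree one.

\subsection{Construction of a surface containing $\cX$}

Choose the coordinates such that the line $X_0=0$ is not tangent to any branch of $\cC$ and such that $(1:0:0)$ does not lie on all tangent lines. Then $z_1$ and $z_2$ have no common zero, and $z_0$ is not identically zero. We define
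\[
\lambda:=d\sqrt{d^*},\qquad b:=\left\lfloor2\sqrt{d^*}\right\rfloor,\qquad j:=\left\lfloor\frac{3d}{4\sqrt{d^*}}\right\rfloor,\qquad N:=bd+jd^*.
\]
Equation \eqref{eq:hyp} says that $\nu d^*\ge\sqrt{48}\,\lambda>6.9\lambda$. Hence
\begin{equation}\label{eq:N}
N\le\frac{11}{4}\lambda<\frac25\,\nu d^*.
\end{equation}

\begin{lemma}\label{lem:relation}
Let $i\in\{1,2\}$. There exists a polynomial $F_i(U_1,U_2,Z)$, of degree at most $b$ in $(U_1,U_2)$ and at most $j$ in $Z$, such that in $\K(\cX)$
\[
F_i\left(\frac{x_1}{x_0},\frac{x_2}{x_0},\frac{z_i}{z_0}\right)=0\qquad\text{and}\qquad\frac{\partial F_i}{\partial Z}\left(\frac{x_1}{x_0},\frac{x_2}{x_0},\frac{z_i}{z_0}\right)\ne0.
\]
\end{lemma}

\begin{proof}
The polynomials satisfying the degree conditions form a space of dimension
\[
(j+1)\binom{b+2}{2}>\frac{3d}{4\sqrt{d^*}}\cdot2d^*=\frac32\lambda.
\]
After homogenization they give sections of the line bundle $x^*\cO(b)\otimes z^*\cO(j)$, which has degree $N$. By Equation \eqref{eq:class} we have $2g>6.9\lambda-2\lambda>N$. Therefore the theorems of Clifford and Riemann--Roch show that the space of sections has dimension at most $N/2+1\le 11\lambda/8+1<3\lambda/2$. So some nonzero polynomial $F$ in our space vanishes on $\cX$. We choose $F$ of smallest total degree.

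By minimality $F$ is not a $p$-th power, and a nonzero partial derivative of $F$ does not vanish identically on $\cX$. Hence at least one partial derivative does not vanish identically on $\cX$. Suppose that $\partial F/\partial Z$ does. Writing $\xi_k=x_k/x_0$, we obtain on $\cX$ the two nontrivial relations
\[
\frac{\partial F}{\partial U_1}\,d\xi_1+\frac{\partial F}{\partial U_2}\,d\xi_2=0\qquad\text{and}\qquad z_1^\nu\,d\xi_1+z_2^\nu\,d\xi_2=0.
\]
Then the morphisms $(\partial F/\partial U_1:\partial F/\partial U_2)$ and $(z_1^\nu:z_2^\nu)$ from $\cX$ to $\PP^1$ coincide. The first has degree at most $N$ and the second has degree $\nu d^*$, which contradicts Equation \eqref{eq:N}.
\end{proof}

We homogenize $F_1$ and $F_2$ to forms of bidegree $(b,j)$ on $\PP^2\times\PP^2$, where $F_i$ involves the coordinates with indices $0$ and $i$ of the second factor. By Lemma \ref{lem:relation}, $J(F_1,F_2)$ is not identically zero. Hence, at the generic point of $\cX$, the scheme $F_1=F_2=0$ is a nonsingular surface which is \'etale over the first plane. Let $V$ be its irreducible component containing $\cX$, and let $S$ and $R$ be as in Lemma \ref{lem:neron}.

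The two projections give morphisms $\pi=x\colon S\to\PP^2$ and $z\colon S\to\PP^2$, extending those on $\cX$. Let $H$ and $H^*$ be the pull-backs of a line under $x$ and $z$, respectively, so that $H\cdot\cX=d$ and $H^*\cdot\cX=d^*$. The curve $\cX$ is not a component of $R$. We write
\[
n:=\deg\pi=H^2\qquad\text{and}\qquad\rho:=R\cdot\cX\ge0.
\]

\begin{lemma}\label{lem:square}
On the surface $S$ one has $\cX^2=\nu d^*+d-\rho$ and $(\nu-1)\cX^2>9d^2$. Moreover, $n<\nu$.
\end{lemma}

\begin{proof}
The adjunction formula gives $\cX^2=2g-2+3d-\rho$, which equals $\nu d^*+d-\rho$ by Equation \eqref{eq:class}. The Jacobian $J(F_1,F_2)$ is a nonzero global section of $x^*\cO(2b)\otimes z^*\cO(2j-3)$ on $\cX$. Hence $\rho\le2N$ by Lemma \ref{lem:neron}. Using Equations \eqref{eq:N} and \eqref{eq:hyp} we find
\[
\cX^2>\frac{\nu d^*}{5}\ge\frac{48\,d^2}{5\nu}.
\]
Since $\nu\ge49$, this implies $(\nu-1)\cX^2>9d^2$. Finally, $n\le d^2/\cX^2<\nu$ by Lemma \ref{lem:hodge}.
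\end{proof}

Now consider the section $f:=z^\nu\cdot x$ of $\cO_S(H+\nu H^*)$. By Equation \eqref{eq:tangent} it vanishes on $\cX$.

\begin{lemma}\label{lem:residual}
The section $f$ is nonzero and has divisor $\cX+D$, where $D$ is effective and has the following properties.
\begin{enumerate}
\item A curve that has multiplicity $m$ in $D$ has multiplicity at least $m-1$ in $R$.
\item No component of $D$ is mapped onto $\cC$ by $\pi$.
\item $D\cdot\cX=\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a point of $S$ at which $f$ vanishes. After permuting the indices, we may assume near this point that $x_0=1$ and that $z_2$ is a unit. Then $f=z_0^\nu+z_1^\nu x_1+z_2^\nu x_2$ and
\[
dx_1\wedge df=z_2^\nu\,dx_1\wedge dx_2.
\]
The right-hand side is nonzero and has divisor $R$ near the point. Hence $f\ne0$, and a curve of multiplicity $m$ in the divisor of $f$ has multiplicity at least $m-1$ in $R$. This proves (1), and shows that $\cX$ has multiplicity one. Part (3) follows from $(\cX+D)\cdot\cX=d+\nu d^*$ and Lemma \ref{lem:square}.

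Suppose that a component $\Gamma$ of $D$ is mapped onto $\cC$. The extension $\K(\Gamma)/\K(\cC)$ has degree at most $n<\nu$. Hence the separable closure of $\K(\cC)$ in it is $E=\K(\Gamma)^{\tau}$, for a power $\tau<\nu$ of $p$. Represent $x$ by elements of $\K(\cC)$, and the restriction of $z$ to $\Gamma$ by elements of $\K(\Gamma)$. Then the coordinates of $z^\nu$ are $p$-th powers in $E$, and differentiating $z^\nu\cdot x=0$ in $E$ gives $z^\nu\cdot dx=0$. Since $E/\K(\cC)$ is separable, this means that at a general point of $\Gamma$ the line $z^\nu$ is the tangent to $\cC$ at $x$. So $\Gamma$ is mapped onto the curve $\cX\subset V$. By Lemma \ref{lem:neron}(1) we get $\Gamma=\cX$, which is impossible because $\cX$ is not a component of $D$.
\end{proof}

\subsection{Comparison of the divisors $D$ and $R$}

Let $d':=D\cdot H$ be the degree of the plane curve $\pi_*D$. We will bound $\rho$ in terms of $d'$, and $d'$ in terms of $\rho$. The first bound expresses that $\pi_*D$ has high contact with $\cC$ below every point of $R\cap\cX$.

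\begin{proposition}\label{prop:contact}
One has $(\nu-1)\rho\le2dd'$.
\end{proposition}

\begin{proof}
Let $Y=(Y_0,Y_1,Y_2)$ be new variables. Take the norm of the linear form $z\cdot Y$ from $\K(S)$ to $\K(\PP^2)$ and rescale it to a polynomial
\[
\Psi(X;Y)=\sum_{|\alpha|=n}\Psi_\alpha(X)Y^\alpha
\]
whose coefficients $\Psi_\alpha$ are forms of the same degree without common factor. Define
\begin{equation}\label{eq:Phi}
\Phi(X):=\sum_{|\alpha|=n}\Psi_\alpha(X)^\nu X^\alpha.
\end{equation}

We claim that $\Phi$ has divisor $\pi_*(\cX+D)$. Indeed, let $\cO$ be the local ring of $\PP^2$ at the generic point of an irreducible curve, and let $\cO'$ be its integral closure in $\K(S)$. As $\cO'$ is a semilocal principal ideal domain, we can represent $z$ by a triple generating the unit ideal of $\cO'$. The norm of $z\cdot Y$ then has coefficients in $\cO$ and takes a unit value for general $Y\in\K^3$. Hence it equals the dehomogenized $\Psi$ up to a unit. Raising its coefficients to the $\nu$-th power gives the norm of $z^\nu\cdot Y$, and substituting $Y=x$ gives the norm of $f$. This proves the claim. By Lemma \ref{lem:residual}(2) we conclude that
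\[
\Phi=\varphi\psi,\qquad\text{where } \deg\psi=d' \text{ and }\varphi\nmid\psi.
\]

Now fix $P\in\cX$, with local ring $\cO_P$. After permuting the indices we may assume that $z_0=1$ near $P$; let $Z_1,Z_2$ be the corresponding affine coordinates of the second plane. For any $c=(c_1,c_2)\in\K^2$, the polynomial
\[
F_c:=\Psi(X;\,-c_1Z_1-c_2Z_2,\,c_1,\,c_2)
\]
vanishes on $V$, because $z\cdot Y$ divides $\Psi(x;Y)$ over $\K(S)$. In particular it vanishes on $\cX$. Therefore, restricting $x$ and $z$ to $\cX$, we have
\begin{equation}\label{eq:Xi}
\Psi(x;Y)=(z\cdot Y)\,\Xi(Y)\qquad\text{with }\Xi\in\cO_P[Y].
\end{equation}
Let $\Xi_0(Y_1,Y_2):=\Xi(-z_1Y_1-z_2Y_2,Y_1,Y_2)$ and let $\delta$ be the smallest valuation of a coefficient of $\Xi_0$. We denote by $\Xi^{(\nu)}$ and $\Xi_0^{(\nu)}$ the polynomials obtained by raising all coefficients to the $\nu$-th power.

The coefficients $\Psi_\alpha^\nu$ in Equation \eqref{eq:Phi} have zero derivatives. So $\nabla\Phi(x)$ is the gradient of $(z^\nu\cdot Y)\,\Xi^{(\nu)}(Y)$ at $Y=x$. As $x_0=-z_1^\nu x_1-z_2^\nu x_2$ on $\cX$, we find
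\[
\nabla\Phi(x)=\Xi^{(\nu)}(x)\,z^\nu=\Xi_0^{(\nu)}(x_1,x_2)\,z^\nu.
\]
On the other hand, $\nabla\Phi(x)=\psi(x)\,w\,z^\nu$ with $w$ as in Lemma \ref{lem:gauss}(3). It follows that $\delta$ is finite and that
\begin{equation}\label{eq:local1}
v_P(\psi(x))\ge\max\{0,\nu\delta-1\}\ge(\nu-1)\delta.
\end{equation}

By Equation \eqref{eq:Xi}, the gradient of $F_c$ with respect to $(Z_1,Z_2)$ restricts on $\cX$ to $-\Xi_0(c)\,c$. For general $c,c'\in\K^2$ we therefore have $v_P(J(F_c,F_{c'}))=2\delta$, and Lemma \ref{lem:neron} gives
\begin{equation}\label{eq:local2}
(R\cdot\cX)_P\le2\delta.
\end{equation}
Equations \eqref{eq:local1} and \eqref{eq:local2} yield $(\nu-1)(R\cdot\cX)_P\le2v_P(\psi(x))$. The proposition follows by summing over $P$ and applying B\'ezout's theorem.
\end{proof}

For the second bound we cannot apply Lemma \ref{lem:hodge} to $D$ itself, since $D^2$ may be negative. We replace $D$ by a divisor built from both $D$ and $R$.

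\begin{proposition}\label{prop:index}
One has $d'\,\cX^2\le4d\rho$. Moreover, if $\rho=0$, then $n=1$.
\end{proposition}

\begin{proof}
By successively blowing down $(-1)$-curves that are contracted by $\pi$, we factor $\pi=\pi_0\circ\sigma$, where $\sigma\colon S\to S_0$ is a composition of blow-ups of points and $\pi_0\colon S_0\to\PP^2$ contracts no $(-1)$-curve. Let $R_0$ be the ramification divisor of $\pi_0$, and let $E_1,\dots,E_s$ be the total transforms on $S$ of the exceptional curves. Then
\[
R=\sigma^*R_0+E_1+\dots+E_s.
\]
The $E_i$ are effective, pairwise orthogonal and orthogonal to $H$ and $\sigma^*R_0$, and $E_i^2=-1$.

The divisor $R_0$ is nef. Indeed, suppose that $R_0\cdot\Gamma<0$ for an irreducible curve $\Gamma$ on $S_0$, and let $H_0$ be the pull-back of a line to $S_0$. Then $\Gamma^2<0$, because $R_0$ is effective, and $K_{S_0}\cdot\Gamma<-3H_0\cdot\Gamma\le0$. So $\Gamma$ is a $(-1)$-curve. But then $K_{S_0}\cdot\Gamma=-1$ forces $H_0\cdot\Gamma=0$, a contradiction.

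Let $\Delta$ be the sum of the components of $D$ that are not contracted by $\pi$, each taken with multiplicity one. There are at most $H\cdot\Delta$ of them, so the adjunction formula gives $\Delta^2+K_S\cdot\Delta\ge-2H\cdot\Delta$. Hence
\begin{equation}\label{eq:Delta}
\Delta^2+R\cdot\Delta\ge0.
\end{equation}
Further, $\Delta\cdot E_i\ge0$ for all $i$. Let $I$ be the set of indices $i$ with $\Delta\cdot E_i>0$, and define
\[
R':=\sigma^*R_0+\sum_{i\in I}E_i,\qquad M:=\Delta+R'.
\]
Since $R_0$ is nef, we have $R'\cdot\Delta=R\cdot\Delta\ge|I|$ and $R'^2\ge-|I|$. Together with Equation \eqref{eq:Delta} this gives
\[
M^2=(\Delta^2+R\cdot\Delta)+R\cdot\Delta+R'^2\ge0.
\]
As $0\le\Delta\le D$ and $0\le R'\le R$, and $\cX$ is a component of neither $D$ nor $R$, Lemma \ref{lem:residual}(3) shows that $0\le M\cdot\cX\le2\rho$. By Lemma \ref{lem:residual}(1) we also have $M\cdot H=(\Delta+R)\cdot H\ge D\cdot H=d'$. Now Lemma \ref{lem:hodge} gives $d'\,\cX^2\le4d\rho$.

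Finally, suppose that $\rho=0$. Then $\sigma^*R_0\cdot\cX=0$, while $R_0^2\ge0$ and $\cX^2>0$. By the Hodge index theorem $\sigma^*R_0$ is numerically trivial, and being effective it is zero. So $\pi_0$ is \'etale, and $n=1$ because $\PP^2$ is simply connected.
\end{proof}

We can now prove the main result of this section. For curves already known to be nonsingular, the shape of the equation is the one found in \cite{Pa,Ho}.

\begin{theorem}\label{thm:smooth}
Let $\cC\colon\varphi=0$ be an irreducible nodal plane curve of degree $d\ge2$ and geometric genus $g$, whose Gauss map has inseparable degree $\nu$. If
\[
\nu\,(2g-2+2d)\ge48\,d^2,
\]
then $\cC$ is nonsingular, and $\varphi=A_0^\nu X_0+A_1^\nu X_1+A_2^\nu X_2$ for certain forms $A_0,A_1,A_2$ without common zeros.
\end{theorem}

\begin{proof}
By Equation \eqref{eq:class}, the hypothesis is exactly \eqref{eq:hyp}. Propositions \ref{prop:contact} and \ref{prop:index} give
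\[
(\nu-1)\,\rho\,\cX^2\le2dd'\,\cX^2\le8d^2\rho.
\]
Since $(\nu-1)\cX^2>9d^2$ by Lemma \ref{lem:square}, we obtain $\rho=0$. Proposition \ref{prop:index} then implies $d'=0$ and $n=1$. Hence $\varphi$ is a constant multiple of the form $\Phi$ in Equation \eqref{eq:Phi}, which for $n=1$ has the required shape.

A common zero of the $A_i$ would be a point of $\cC$ of multiplicity at least $\nu>2$, so there is none. As $\partial_i\varphi=A_i^\nu$, the curve $\cC$ is nonsingular.
\end{proof}

\section{Nodal Frobenius nonclassical curves of small degree}\label{sec:frob}

In this section we show that, for a nodal $q$-Frobenius nonclassical curve of small degree, $q$ is a power of $\nu$. By Theorem \ref{thm:smooth} and Lemma \ref{lem:SV}, such a curve gives rise to a polynomial identity
\[
\sum_iX_i^{q/\nu}A_i=h\sum_iA_i^\nu X_i.
\]
From it we will recursively construct identities of the same kind, in which the exponent $q/\nu$ is replaced by $q/\nu^2$, $q/\nu^3$, and so on. Differentiating a lacunary identity in order to find a subfield is reminiscent of the work on directions in \cite{BBBSS}. In what follows, $I$ and $J$ denote words in the letters $0,1,2$, and juxtaposition denotes concatenation.

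\begin{proposition}\label{prop:descent}
Let $\nu\ge9$ and $Q\ge1$ be powers of $p$, and let $j\ge1$. Let $B_J\in\K[X]$, for $J$ of length $j$, be forms of the same degree, not all zero and without common factor. Suppose that there is a nonzero form $h$ with $\deg h\le3Q/(\nu+2)$ such that
\begin{equation}\label{eq:level}
\sum_{i=0}^2X_i^QB_{iI}=h\sum_{i=0}^2B_{Ii}^\nu X_i\qquad\text{for all $I$ of length $j-1$.}
\end{equation}
Then $Q=\nu^m$ for some integer $m\ge0$.
\end{proposition}

\begin{proof}
We use induction on $Q$. Let $a$ be the degree of the $B_J$. The partial derivatives of $\sum_iB_{Ii}^\nu X_i$ are the $B_{Ii}^\nu$, so the right-hand side of Equation \eqref{eq:level} is nonzero for some $I$. Comparing degrees we get
\begin{equation}\label{eq:degh}
\deg h=Q-1-(\nu-1)a.
\end{equation}
If $Q<\nu$, this forces $a=0$ and $Q-1\le3Q/11$, so that $Q=1$. From now on we assume $Q\ge\nu$.

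The rational functions $u_J:=B_J/h$ are homogeneous of degree $\nu a+1-Q\equiv1\pmod p$. By Euler's formula, and by differentiating Equation \eqref{eq:level} after dividing it by $h$, we obtain
\begin{equation}\label{eq:two}
u_J=\sum_{l=0}^2X_l\,\partial_lu_J\qquad\text{and}\qquad\sum_{i=0}^2X_i^Q\,\partial_lu_{iI}=B_{Il}^\nu.
\end{equation}

We first claim that every $\partial_lu_J$ is a $\nu$-th power in $\K(X)$. Fix $I$ and $l$, and let $\tau\le\nu$ be the largest power of $p$ such that $\partial_lu_{iI}=c_i^\tau$ with $c_i\in\K(X)$ for $i=0,1,2$. Suppose that $\tau<\nu$. Then some $c_i$ is not a $p$-th power, so there is an index $k$ for which the $\partial_kc_i$ are not all zero. The $c_i$ are homogeneous of degree $(a-\deg h-1)/\tau$, and their least common denominator $w$ satisfies $w^\tau\mid h^2$. Taking the $\tau$-th root of the second identity in \eqref{eq:two} and applying $\partial_k$, we find
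\[
\sum_{i=0}^2X_i^{Q/\tau}\,w^2\partial_kc_i=0.
\]
Here the $w^2\partial_kc_i$ are forms of degree less than $(3\deg h+a)/\tau$. By Equation \eqref{eq:degh} and the assumption $\nu\ge9$,
\[
3\deg h+a\le\frac{9Q}{\nu+2}+\frac{Q}{\nu-1}<Q.
\]
So the three summands have degree less than $2Q/\tau$, and no monomial can occur in two of them. Hence they are all zero. This contradiction proves the claim.

We can therefore write $\partial_lu_J=(B_{Jl}/\beta)^\nu$, where $\beta$ is a quotient of nonzero forms and the $B_{Jl}$, indexed by the words of length $j+1$, are forms of the same degree without common factor. By the first identity in \eqref{eq:two} they are not all zero. With $\kappa:=\beta^\nu/h$, the identities \eqref{eq:two} become
\begin{equation}\label{eq:new}
\sum_{l=0}^2B_{Jl}^\nu X_l=\kappa B_J\qquad\text{and}\qquad\sum_{i=0}^2X_i^{Q/\nu}B_{iJ}=\beta B_J
\end{equation}
for all $J$ of length $j$. Since the $B_J$ have no common factor, $\kappa$ is a polynomial. It is squarefree, because a repeated factor of $\kappa$ would divide all the derivatives $\partial_l(\kappa B_J)=B_{Jl}^\nu$.

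Let $h':=\beta/\kappa$, so that $h=\kappa^{\nu-1}h'^\nu$. Every irreducible form occurs in $\kappa^{\nu-1}$ with multiplicity less than $\nu$. Hence $h'$ is a polynomial, and
\[
\deg h'\le\frac{\deg h}{\nu}\le\frac{3(Q/\nu)}{\nu+2}.
\]
By Equation \eqref{eq:new}, the forms $B_{Jl}$ satisfy Equation \eqref{eq:level} with $(Q/\nu,j+1,h')$ in place of $(Q,j,h)$. The induction hypothesis now shows that $Q/\nu$ is a power of $\nu$.
\end{proof}

\begin{theorem}\label{thm:subfield}
Let $q$ be a power of $p$ and let $\cC$ be an irreducible nodal $q$-Frobenius nonclassical plane curve of degree $d$, where $2\le d\le q/50$. Then $\cC$ is nonsingular, and the inseparable degree $\nu$ of its Gauss map is the order of a proper subfield of $\F_q$. Moreover,
\[
\nu\ge49,\qquad d\equiv1\pmod\nu\qquad\text{and}\qquad\frac{q-4}{\nu+2}+3\le d\le\frac{q-1}{\nu-1}.
\]
\end{theorem}

\begin{proof}
The lower bound for $d$ is part of Lemma \ref{lem:SV}. It implies $\nu+2>q/d\ge50$, that is, $\nu\ge49$. Using the same lemma again,
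\[
\nu^2d^*\ge\frac{\nu}{\nu+2}\,qd\ge\frac{49}{51}\cdot50\,d^2>48\,d^2.
\]
By Theorem \ref{thm:smooth}, $\cC$ is nonsingular and $\varphi=\sum_iA_i^\nu X_i$, where the $A_i$ are forms of some degree $a$ without common zeros. Then $d=\nu a+1$, $z=(A_0(x):A_1(x):A_2(x))$ and $d^*=ad$.

Let $\mu=q/\nu>1$. By Lemma \ref{lem:SV} we have $(\nu+2)a>\mu$, and there is a form $h$ such that
\[
\sum_{i=0}^2X_i^\mu A_i=h\sum_{i=0}^2A_i^\nu X_i.
\]
As $a<\mu$, the three summands on the left have no monomial in common, so $h\ne0$. Hence
\[
0\le\deg h=\mu-1-(\nu-1)a<\mu-\frac{\nu-1}{\nu+2}\,\mu=\frac{3\mu}{\nu+2}.
\]
The inequality on the left gives $d=\nu a+1\le(q-1)/(\nu-1)$. The one on the right allows us to apply Proposition \ref{prop:descent} with $j=1$ and $Q=\mu$. It follows that $q=\nu^m$ for some $m\ge2$.
\end{proof}

\section{Large complete arcs in planes of even order}\label{sec:arcs}

In this section we apply Theorem \ref{thm:subfield} to arcs. Let $q$ be even, let $\K$ be the algebraic closure of $\F_q$, and let $\cA$ be an arc in $\PG(2,q)$ of size $k=q+2-t$, where $t\ge1$ and $k\ge t+2$. A line meeting $\cA$ in exactly one point is called a tangent of $\cA$. Each point of $\cA$ lies on exactly $t$ tangents.

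We view the lines of $\PG(2,q)$ as the $\F_q$-rational points of the dual plane, which has coordinates $X$. For each $a\in\cA$ we fix a representative in $\F_q^3$ and write $\ell_a:=a\cdot X$, using the same symbol for the line $\ell_a=0$. Of the $q+1$ rational points of $\ell_a$, there are $k-1$ that lie on another line $\ell_b$ with $b\in\cA$. The remaining $t$ are the tangents at $a$.

We use the following theorem of Segre \cite{Se}, see also \cite[Chapter 10]{Hi}.

\begin{theorem}[Segre]\label{thm:segre}
Under the above assumptions, there exists a nonzero form $T\in\F_q[X]$ of degree $t$ which vanishes at all tangents of $\cA$.
\end{theorem}

No $\ell_a$ divides $T$. Otherwise $T/\ell_a$, which has degree $t-1$, would have $t$ zeros on each of the other $k-1$ lines $\ell_b$ and would be divisible by all of them. Consequently, the zeros of $T$ on $\ell_a$ are exactly the $t$ tangents at $a$. We now consider the form
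\[
G:=T\prod_{a\in\cA}\ell_a,
\]
which has degree $q+2$. Up to a constant, its gradient does not depend on the arc.

\begin{lemma}\label{lem:gradient}
There exists a nonzero constant $c$ such that $\nabla G=c\,(X\times X^q)$.
\end{lemma}

\begin{proof}
On the line $\ell_a$ we have $\nabla G=(G/\ell_a)\,a$. Since $a\cdot X=a\cdot X^q=0$ on this line, we also have there $X\times X^q=\omega_a\,a$ for some binary form $\omega_a$. On $\ell_a$, both $G/\ell_a$ and $\omega_a$ are nonzero forms of degree $q+1$ vanishing at all $q+1$ rational points. Hence $\nabla G=c_a(X\times X^q)$ on $\ell_a$, for a constant $c_a\ne0$.

We show that $c_a=c_b$ for distinct $a,b\in\cA$. A linear change of coordinates over $\F_q$ multiplies all these constants by the same determinant. So we may assume that $\ell_a=X_1$, $\ell_b=X_2$ and $G=X_1X_2U$. On $X_1=0$ we have
\[
X_2U=\partial_1G=c_a(X_0^qX_2+X_0X_2^q),
\]
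whence $c_a=U(1,0,0)$. As the characteristic is two, the same computation on $X_2=0$ gives $c_b=U(1,0,0)$. We denote the common value by $c$.

The form $W:=X_0X_1X_2(X_0^{q-1}+X_1^{q-1}+X_2^{q-1})$ satisfies $\nabla W=X\times X^q$. Let $v\in\K^3$ be such that $\ell_a(v)\ne0$ for all $a\in\cA$, and let $\partial_v:=v\cdot\nabla$. By the above, $G_v:=\partial_v(G-cW)$ is divisible by every $\ell_a$. In characteristic two one has $\partial_v^2=0$. Writing $G_v=\ell_aG'$, we get $0=\partial_vG_v=\ell_a(v)G'+\ell_a\partial_vG'$, so that $\ell_a^2$ divides $G_v$. But $G_v$ has degree $q+1<2k$, and therefore $G_v=0$. Since the admissible vectors $v$ span $\K^3$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:envelope}
The form $T$ is squarefree, and every irreducible component over $\K$ of the curve $T=0$ is nodal and $q$-Frobenius nonclassical. If $\cA$ is complete, then no component is a line.
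\end{lemma}

\begin{proof}
By Lemma \ref{lem:gradient}, a singular point of $G=0$ satisfies $X\times X^q=0$, so it is $\F_q$-rational. After a change of coordinates over $\F_q$ we may assume that it is $(1:0:0)$. Since $\partial_1G(1,X_1,X_2)=c(X_2+X_2^q)$, the quadratic part of $G(1,X_1,X_2)$ has the form $\alpha X_1^2+cX_1X_2+\beta X_2^2$ with $c\ne0$. In characteristic two this is a product of two non-proportional linear forms. Hence $G$ is squarefree and $G=0$ is nodal, and so is each of its components. Further, $X^q\cdot\nabla G=0$ by Lemma \ref{lem:gradient}. As $G$ is squarefree, every irreducible factor $\varphi$ of $G$ divides $X^q\cdot\nabla\varphi$.

Suppose that $T=0$ contains a line $L$. For each $a\in\cA$, it meets $\ell_a$ in a tangent at $a$. These are $k\ge2$ distinct rational points, so $L$ is given by $b\cdot X=0$ for a point $b$ of $\PG(2,q)$. This point is not in $\cA$, and all lines joining it to points of $\cA$ are tangents. Hence $\cA\cup\{b\}$ is an arc and $\cA$ is not complete.
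\end{proof}

We now arrive at the main result.

\begin{theorem}\label{thm:arcs}
Let $q$ be even and let $\cA$ be a complete arc in $\PG(2,q)$ of size $q+2-t$, where $1\le t\le q/50$. Then the irreducible components of Segre's curve $T=0$ are nonsingular. Their degrees $d_1,\dots,d_s$ satisfy $t=d_1+\dots+d_s$, and for each $i$ there is a proper subfield of $\F_q$ of order $r_i\ge64$ such that
\[
d_i\equiv1\pmod{r_i}\qquad\text{and}\qquad\frac{q-4}{r_i+2}+3\le d_i\le\frac{q-1}{r_i-1}.
\]
\end{theorem}

\begin{proof}
The assumption on $t$ implies $q+2-t\ge t+2$. By Lemma \ref{lem:envelope}, every component of $T=0$ satisfies the hypotheses of Theorem \ref{thm:subfield}. We take for $r_i$ the inseparable degree of the Gauss map of the $i$-th component. It is a power of two which is at least $49$, hence at least $64$.
\end{proof}

\begin{corollary}\label{cor:second}
Let $q\ge8$ be even and let $r$ be the order of the largest proper subfield of $\F_q$.
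\begin{enumerate}
\item If $r\le32$, in particular if $q=2^e$ with $e$ prime, then $m'(2,q)<49q/50+2$. In other words, every arc with at least $49q/50+2$ points is contained in a hyperoval.
\item If $r\ge64$, then $m'(2,q)\le q-1-(q-4)/(r+2)$.
\item If $q\ge2^{17}$ is not a square, then $m'(2,q)<q-q^{2/3}+2q^{1/3}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Consider a complete arc of size $q+2-t$ with $t\ge1$. If $r\le32$, then Theorem \ref{thm:arcs} shows that $t>q/50$, which is (1). If $r\ge64$, then $q\ge2^{12}$ and $(q-4)/(r+2)+3\le q/66+3\le q/50$. Hence $t\ge(q-4)/(r+2)+3$, trivially if $t>q/50$ and by Theorem \ref{thm:arcs} otherwise. This is (2).

For (3), let $u:=q^{1/3}>50$. Since $q$ is not a square, $r\le u$. The claim follows from (1) and (2), because $q/50>u^2$ and $(q-4)/(u+2)>u^2-2u$.
\end{proof}

For square $q$, Theorem \ref{thm:arcs} also gives information on the sizes below $m'(2,q)$.

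\begin{corollary}\label{cor:third}
Let $q\ge2^{14}$ be an even square and let $\cA$ be a complete arc in $\PG(2,q)$ of size $q+2-t$, where $t\le q/50$. If $t\le q^{2/3}-2q^{1/3}$, or if $q=4^e$ with $e$ prime, then $t$ is a multiple of $\sqrt q+1$. In particular, every complete arc in $\PG(2,q)$ has $q+2$ points, $q-\sqrt q+1$ points, or at most $q-2\sqrt q$ points.
\end{corollary}

\begin{proof}
We may assume $t\ge1$ and use the notation of Theorem \ref{thm:arcs}. If $r_i=\sqrt q$, then both bounds for $d_i$ equal $\sqrt q+1$. Otherwise $64\le r_i\le q^{1/3}$ and $d_i>q^{2/3}-2q^{1/3}$, which is excluded by either of the two hypotheses. The last statement follows, since for $q\ge2^{14}$ both $q/50$ and $q^{2/3}-2q^{1/3}$ exceed $2\sqrt q+2$.
\end{proof}

\begin{remark}
Subfields of every index occur in Theorem \ref{thm:subfield}. Indeed, if $q=r^m$ with $m\ge2$ and $d=(q-1)/(r-1)$, then $\varphi=X_0^d+X_1^d+X_2^d$ defines a nonsingular curve with $\nu=r$ and $X^q\cdot\nabla\varphi=\varphi^r$, and $d\le q/50$ as soon as $r\ge 64$. We do not know whether a curve belonging to a subfield of index $m\ge3$ can actually occur in Theorem \ref{thm:arcs}. If it cannot, then the bound in Corollary \ref{cor:second}(1) holds for every even non-square $q$.
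\end{remark}

\end{document}
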